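\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPbar}{\overline{\mathbb{CP}^2}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\title{Dissolving spin complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
How many copies of $S^2\times S^2$ must be added to a simply connected algebraic surface before it splits into standard pieces? For a complete intersection that is not spin, one is enough by the work of Mandelbaum and Moishezon. We settle the remaining case: after a single stabilization, every spin complete intersection surface is diffeomorphic to a connected sum of K3 surfaces and copies of $S^2\times S^2$. The same holds for spin iterated cyclic covers of the plane. We also show that the sum of two oppositely oriented complete intersections other than $\CP^2$ splits without any stabilization, as Gompf proved for elliptic surfaces.
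\end{abstract}
\maketitle

\section{Introduction}
A theorem of Wall \cite{wall2} says that closed simply connected smooth 4-manifolds with isomorphic intersection forms become diffeomorphic after connected sum with enough copies of $S=S^2\times S^2$. It is a long-standing question whether one copy always suffices. Algebraic surfaces are the classical test case, since each simply connected one has the intersection form of a standard manifold. Here \emph{standard} means a connected sum of copies of $\CP^2$ and $\CPbar$, or of $S$ and $K3$, or of $S$ and $\overline{K3}$. Following Gompf \cite{gompf}, we say that a manifold \emph{dissolves} if it is diffeomorphic to a standard one. The question is then whether $X\#S$ dissolves for every simply connected algebraic surface $X$.

For elliptic surfaces the answer is yes, and more is known.

\begin{theorem}[Moishezon \cite{moishezon}, Mandelbaum \cite{mandelbaum2}, Gompf \cite{gompf}]\label{T:elliptic}
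If $E$ and $E'$ are simply connected elliptic surfaces, then $E\#\CP^2$, $E\#S$ and $E\#\overline{E'}$ dissolve.
\end{theorem}

The basic examples of general type are the complete intersections and, more generally, the \emph{iterated cyclic covers} of the plane. Such a cover is given by equations
$$w_i^{d_i}=f_i(x_0,x_1,x_2),\qquad i=1,\dots,r,$$
in the total space of $\bigoplus\cO(m_i)\to\CP^2$. Here $d_i$ and $m_i$ are positive integers, and the $f_i$ define smooth curves of degrees $d_im_i$ with normal crossings. When all $m_i=1$ this is a smooth complete intersection of multidegree $(d_1,\dots,d_r)$ in $\CP^{r+2}$, and any other one of that multidegree is diffeomorphic to it. These surfaces are a source of exotic smooth structures. Ebeling \cite{ebeling} found two complete intersections that are homeomorphic but not diffeomorphic, and Salvetti \cite{salvetti} found arbitrarily large collections of iterated cyclic covers with this property.

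\begin{theorem}[Mandelbaum-Moishezon \cite{mm1,mm2}, Braungardt-Kotschick \cite{bk}]\label{T:acd}
If $X$ is a complete intersection or an iterated cyclic cover of the plane, then $X\#\CP^2$ dissolves.
\end{theorem}

If $X$ is not spin, then $X\#S\cong X\#\CP^2\#\CPbar$, so this answers the question. If $X$ is spin it does not, because the summand $\CP^2$ changes the type of the intersection form. Hanke, Kotschick and Wehrheim \cite{hkw} constructed many spin symplectic manifolds that dissolve after one stabilization. For complete intersections, however, the spin case was to our knowledge open even for the sextic in $\CP^3$.

\begin{thm}\label{T:main}
If $X$ is a spin iterated cyclic cover of the plane, in particular a spin complete intersection, then $X\#(S^2\times S^2)$ dissolves.
\end{thm}

Together with Theorem \ref{T:acd}, this shows that any two iterated cyclic covers with isomorphic intersection forms are diffeomorphic after one stabilization. The first few cases of general type are as follows.\\
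\begin{center}\begin{tabular}{lccc}
$X$ & $b_2(X)$ & $\sigma(X)$ & $X\#S$\\ \hline
double plane branched in degree $10$ & $74$ & $-48$ & \rule{0mm}{5mm}$3K3\,\#\,5S$\\
sextic in $\CP^3$ & $106$ & $-64$ & $4K3\,\#\,10S$\\
multidegree $(4,3)$ in $\CP^4$ & $142$ & $-80$ & $5K3\,\#\,17S$\\
octic in $\CP^3$ & $302$ & $-160$ & $10K3\,\#\,42S$
\end{tabular}\end{center}
\medskip

We also prove the analogue of the last assertion of Theorem \ref{T:elliptic}.

\begin{thm}\label{T:opposite}
If $V$ and $V'$ are complete intersection surfaces, spin or not, and neither is $\CP^2$, then $V\#\overline{V'}$ dissolves.
\end{thm}

Mandelbaum and Moishezon \cite{mm2} showed that the conclusion of Theorem \ref{T:acd} holds for hypersurface sections of large degree in any simply connected projective threefold. This too has a spin counterpart.

\begin{thm}\label{T:ample}
Let $Z$ be a simply connected smooth projective variety of dimension $r+2\ge3$, and let $H$ be very ample. For all but finitely many $(d_1,\dots,d_r)$, a spin surface that is a transverse intersection of divisors in $|d_1H|,\dots,|d_rH|$ dissolves after one stabilization.
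\end{thm}

The question for arbitrary simply connected surfaces remains open.

The proofs follow the plan of \cite{mandelbaum1,mm1,mm2}. A degeneration exhibits the surface as a sum of two simpler ones along a curve. One stabilization turns this into an ordinary connected sum and releases new $S^2\times S^2$ summands, which pay for the next step. The difficulty is that the usual degenerations of a spin surface have components that are not spin. We give three degenerations for which the whole associated cobordism is spin. One of them splits off an elliptic surface that need not be simply connected, and we identify the result of killing its fundamental group.

%
%
\section{Fibre sums}\label{S:sums}

All manifolds are smooth and oriented, and diffeomorphisms preserve orientation. We use two facts from \cite{wall1}. Surgery on a null-homotopic circle in a 4-manifold $M$ yields $M\#S$ or $M\#\CP^2\#\CPbar$. If $M$ is simply connected and not spin, these two manifolds are diffeomorphic.

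Call $\CP^2$, $\CPbar$, $S$, $K3$ and $\overline{K3}$ \emph{blocks}. A connected sum of blocks that includes a copy of $S$ dissolves. This follows from the second fact above and the relations $K3\#\CP^2\cong4\CP^2\#19\CPbar$ and $K3\#\overline{K3}\cong22S$ given by Theorem \ref{T:elliptic}. For a closed simply connected $M$, let $s(M)$ be the least $k\ge1$ such that
$$M\#kS\cong N\#kS$$
for some connected sum of blocks $N$, and set $s(M)=\infty$ if there is no such $k$. Thus $M\#S$ dissolves whenever $s(M)=1$.

Write $E(n)$ for the fibre sum of $n$ rational elliptic surfaces $E(1)$. For even $n>0$, Theorem \ref{T:elliptic} gives $E(n)\#S\cong\frac n2K3\,\#\,\frac n2S$, so $s(E(n))=1$. Theorem \ref{T:acd} gives $s(X)=1$ for every iterated cyclic cover $X$ that is not spin.

\begin{lemma}\label{L:count}
Let $M$, $M_1$ and $M_2$ be closed and simply connected, and suppose $M\#S\cong M_1\#M_2\#2gS$ with $g\ge1$. Then
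$$s(M)\le\max\{1,\ s(M_1)-2g+1,\ s(M_2)-2g+1\}.$$
\end{lemma}

\proof
Let $k$ be the right-hand side, which we may assume finite. Then $M\#kS\cong M_1\#M_2\#(2g+k-1)S$. Since $2g+k-1\ge s(M_i)$, we can replace first $M_1$ and then $M_2$ by sums of blocks while keeping all the copies of $S$. There are at least $k$ of these copies.
\endproof

Let a closed connected surface $C$ of genus $g$ be embedded in closed connected 4-manifolds $M_1$ and $M_2$, and fix an orientation-reversing isomorphism between the two normal disk bundles. We denote both bundles by $\nu$. Attaching $\nu\times[-1,1]$ to $(M_1\sqcup M_2)\times[0,1]$ along the two copies of $\nu\times\{1\}$ gives a cobordism $T$ from $M_1\sqcup M_2$ to the \emph{fibre sum} $M=M_1\#_CM_2$. We call $T$ the \emph{trace} of the sum. It is homotopy equivalent to $M_1\cup_CM_2$.

The next lemma is due to Mandelbaum \cite{mandelbaum1}; see also \cite{gompf,hkw,baykur}. We include the proof because we need to allow $M_2$ to have a fundamental group. In a 4-manifold with a spin structure, \emph{spin surgery} on a circle means surgery with the unique framing for which the spin structure extends over the corresponding 5-dimensional 2-handle. The result depends only on the spin structure and the free homotopy class of the circle.

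\begin{lemma}\label{L:mandelbaum}
Let $M=M_1\#_CM_2$, with $M$ and $M_1$ simply connected. Assume either that the trace is spin, or that neither $M$ nor $M_1$ is spin. Let $\gamma_1,\dots,\gamma_{2g}$ be the edges of a cell structure on $C$ with one vertex and one face, and suppose that $\gamma_1,\dots,\gamma_j$ generate $\pi_1(M_2)$. Then
$$M\#S\cong M_1\#M_2'\#(2g-j)S,$$
where $M_2'$ is obtained from $M_2$ by surgery on circles homotopic to $\gamma_1,\dots,\gamma_j$. If the trace is spin, these are spin surgeries. In particular, if $M_2$ is simply connected, then $M\#S\cong M_1\#M_2\#2gS$.
\end{lemma}

\proof
The cell structure gives a decomposition of $T$ relative to $M_1\sqcup M_2$ with one 1-handle, $2g$ 2-handles and one 3-handle. Let $\widehat M$ be the level just below the 3-handle. Seen from above, $\widehat M$ is the result of one surgery on a circle in $M$. It is therefore the connected sum of $M$ and an $S^2$-bundle over $S^2$.

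Seen from below, $\widehat M$ is obtained from $M_1\#M_2$ by surgery on $2g$ circles, the $i$th of which follows $\gamma_i$ in $M_2$ and returns along $\gamma_i$ in $M_1$. Since $M_1$ is simply connected, these circles are homotopic, hence isotopic, to circles representing the $\gamma_i$ in $M_2$. The first $j$ surgeries give the simply connected manifold $M_1\#M_2'$, and each of the others adds an $S^2$-bundle summand.

If $T$ is spin, then all the surgeries are spin and $\widehat M$ is spin, so all the bundles are trivial. If neither $M$ nor $M_1$ is spin, any nontrivial bundle in either description can be replaced by $S$.
\endproof

%
%
\section{Degenerations}\label{S:degenerations}

Let $\cV$ be a smooth complex threefold with a proper holomorphic map $t$ to a disk. Suppose that the divisor $\{t=0\}$ is $M_1+M_2$, where $M_1$ and $M_2$ are smooth surfaces meeting transversely along a connected curve $C$. The normal bundles of $C$ in $M_1$ and $M_2$ are $N_1=\cO(M_2)|_C$ and $N_2=\cO(M_1)|_C$. The function $t$ trivializes $\cO(M_1)\otimes\cO(M_2)$, so a hermitian metric gives a conjugate-linear isomorphism $\cO(M_1)\cong\cO(M_2)$. Near $C$ the map $t$ has the form $(x,y,z)\mapsto xy$, and a nearby fibre is the sum $M_1\#_CM_2$ formed with the resulting isomorphism $N_1\cong N_2$; see \cite{mm2}.

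\begin{lemma}\label{L:w2}
Under $T\simeq M_1\cup M_2$, the class $w_2(T)$ is the restriction of $K_\cV+M_2$, reduced modulo $2$.
\end{lemma}

\proof
The tangent bundle of $T$ is stably the bundle $\tau$ on $M_1\cup M_2$ obtained by gluing $TM_1$ to $TM_2$ by the isomorphism $TC\oplus N_1\cong TC\oplus N_2$. Let $\Lambda$ be the real plane bundle underlying both $\cO(M_1)$ and $\cO(M_2)$. Then $T\cV|_{M_i}\cong TM_i\oplus\Lambda$, and over $C$ we have
$$T\cV|_C=TC\oplus N_1\oplus N_2=TC\oplus\Lambda\oplus\Lambda.$$
So $T\cV|_{M_1\cup M_2}$ and $\tau\oplus\Lambda$ are glued from the same two bundles, by maps that differ by the interchange of the two copies of $\Lambda$. Give $\Lambda$ the complex structure of $\cO(M_1)$. The interchange is then a constant matrix in the connected group $\mathrm{GL}_2(\C)$, so it is homotopic to the identity. Hence $T\cV|_{M_1\cup M_2}\cong\tau\oplus\Lambda$, and the Whitney formula gives the claim.
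\endproof

Now let $Z$ be a smooth projective variety of dimension $r+2$, and let $A$ be a globally generated line bundle on $Z$. We write $V(d_1,\dots,d_r)$ for a transverse intersection of members of $|d_1A|,\dots,|d_rA|$. Such intersections form a connected family, so the diffeomorphism type is well defined. In our applications $A$ is ample on the general ones, and all the surfaces and curves in the next statement are connected.

\begin{proposition}\label{P:cuts}
There are the following fibre sum decompositions.\\
(1) If $d_1\ge3$, then
$$V(d_1,d_2,\dots,d_r)\cong V(d_1-2,d_2,\dots,d_r)\,\#_C\,D,$$
where $D$ is a double cover of $V(1,d_2,\dots,d_r)$ branched along a smooth curve in $|2(d_1-1)A|$.\\
(2) If $d_1,d_2\ge2$, then $V(d_1,\dots,d_r)$ is diffeomorphic to
$$V(d_1-1,d_2-1,d_3,\dots,d_r)\,\#_C\,V(d_1+d_2-1,1,d_3,\dots,d_r).$$
In both cases $C$ is cut out on the first summand by a member of $|A|$. Moreover, $w_2(T)$ is the pull-back of $K_Z+(\sum d_i)A$, reduced modulo $2$, under the natural map to $Z$ from the union of the two summands.
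\end{proposition}

\proof
Let $Y=\{y=0\}$ be a general member of $|A|$, and let $\cZ$ be the blow-up of $Z\times\C$ along $Y\times\{0\}$. Write $t$ for the coordinate on $\C$. The fibre $\{t=0\}$ of $\cZ$ is the union of $Z$ and the exceptional divisor $P$. The latter is a $\CP^1$-bundle over $Y$ with fibre coordinates $[y:t]$, and it meets $Z$ transversely along $Y$. Suppressing pull-backs, we have $K_\cZ=K_Z+P$.

Put $(\mu_1,\dots,\mu_r)=(2,0,\dots,0)$ in case (1) and $(1,1,0,\dots,0)$ in case (2). The line bundle $d_iA-\mu_iP$ on $\cZ$ is generated by the sections
$$F_i=\sum_{j=0}^{\mu_i}f_{ij}\,y^jt^{\mu_i-j},\qquad f_{ij}\in H^0(Z,(d_i-j)A).$$
By Bertini's theorem, general $F_1,\dots,F_r$ cut out a smooth threefold $\cV$ transverse to $Z$, $P$ and $Z\cap P$. For small $t\ne0$ its fibre is a $V(d_1,\dots,d_r)$. Its central fibre has the components
$$M_1=\cV\cap Z=V(d_1-\mu_1,\dots,d_r-\mu_r),\qquad M_2=\cV\cap P,$$
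which meet transversely along $C=M_1\cap Y$. Since $\sum\mu_i=2$, adjunction gives
$$K_\cV+M_2=K_Z+P+\sum(d_iA-\mu_iP)+P=K_Z+\Big(\sum d_i\Big)A.$$
The claim about $w_2(T)$ now follows from Lemma \ref{L:w2}.

It remains to identify $M_2$. In case (1) it lies over the surface $Y\cap\{f_{20}=\dots=f_{r0}=0\}$ and has the equation
$$f_{12}y^2+f_{11}yt+f_{10}t^2=0.$$
The three general coefficients have no common zero on this surface. So $M_2$ is a double cover of it, branched along the curve $f_{11}^2-4f_{10}f_{12}=0$. This curve is smooth because $M_2$ is.

In case (2), $M_2$ lies over the threefold $Y\cap\{f_{30}=\dots=f_{r0}=0\}$ and has the equations
$$f_{11}y+f_{10}t=0,\qquad f_{21}y+f_{20}t=0.$$
The four general coefficients have no common zero on this threefold. So $M_2$ projects isomorphically onto the divisor $f_{11}f_{20}-f_{10}f_{21}=0$, which is in the class $(d_1+d_2-1)A$.
\endproof

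%
%
\section{Cyclic covers}\label{S:covers}

In this section $Y$ is a simply connected smooth projective surface. For an ample globally generated line bundle $L$ on $Y$, let $Y(d,L)$ be the cover $w^d=f$ in the total space of $L$, where $f\in H^0(dL)$ defines a smooth curve $R$. Its canonical class is the pull-back of $K_Y+(d-1)L$. The following is well known.

\begin{lemma}\label{L:basic}
The surface $Y(d,L)$ is simply connected, and the pull-back $H^2(Y;\Z/2)\to H^2(Y(d,L);\Z/2)$ is injective.
\end{lemma}

\proof
The curve $R$ is connected and has positive square, so $\pi_1(Y\setminus R)$ is abelian by \cite[Proposition 3.27]{nori}. It is therefore generated by a meridian, and every cyclic cover totally branched along $R$ is simply connected. Factor the given cover into covers $X'\to X$ of prime degree. For odd degree the pull-back is injective by the projection formula. For degree $2$, the transfer sequence with $\Z/2$ coefficients
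$$H^1(X,R)\longrightarrow H^2(X)\longrightarrow H^2(X')$$
is exact. Its first group vanishes because $X$ is simply connected and the branch curve is connected.
\endproof

We first specialize Proposition \ref{P:cuts} to these covers.

\begin{proposition}\label{P:cover-cuts}
There are decompositions
\begin{align}
Y(d,L)&\cong Y(d-2,L)\,\#_C\,Y(2,(d-1)L)\quad\text{for }d\ge3,\label{E:one}\\
Y(2,L)(2,L)&\cong Y\,\#_C\,Y(3,L).\label{E:two}
\end{align}
In both, $C$ is in the class $L$ on the first summand, and the trace is spin if the left-hand side is spin.
\end{proposition}

\proof
Take $r=1$ for \eqref{E:one} and $r=2$ for \eqref{E:two}. Let $Z$ be the fibrewise projective completion of the total space of $L^{\oplus r}$, let $Z_\infty=Y\times\CP^{r-1}$ be the divisor at infinity, and let $A=Z_\infty+L$. The sections of $dA$ are the polynomials $\sum_{|\alpha|\le d}a_\alpha w^\alpha$ with $a_\alpha\in H^0(Y,(d-|\alpha|)L)$. In particular $A$ is globally generated. For $r=1$ we have $V(d)\cong Y(d,L)$, and for $r=2$ we have $V(d_1,d_2)\cong Y(d_1,L)(d_2,L)$. The two decompositions are thus the two cases of Proposition \ref{P:cuts}.

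On $Z_\infty$ the sections of $dA$ restrict to forms in $r$ variables with constant coefficients. For general choices in the proof of Proposition \ref{P:cuts}, the images of both summands therefore miss $Z_\infty$. On $Z\setminus Z_\infty$ the class $K_Z+(\sum d_i)A$ is the pull-back of $K_Y+\sum(d_i-1)L$. If the left-hand side is spin, this last class is even by Lemma \ref{L:basic}.
\endproof

These two operations lower the degree of a cover. To lower the degree of a branch curve we will split off an elliptic surface whose base may have positive genus. We use the classification of such surfaces \cite[Section 8.3]{gs}. Let $E\to B$ be a relatively minimal elliptic surface without multiple fibres and with $\chi(\cO_E)=n>0$. Then $\pi_1(E)\cong\pi_1(B)$, and $E$ is diffeomorphic to the fibre sum of $B\times T^2$ with $n$ copies of $E(1)$.

\begin{lemma}\label{L:elliptic}
Let $E\to B$ be as above, with $B$ of genus $h$, and fix a spin structure on $E$. Then $n$ is even, and spin surgery on standard generators $a_1,b_1,\dots,a_h,b_h$ of $\pi_1(B)$ turns $E$ into $E(n)\#2hS$.
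\end{lemma}

\proof
Every automorphism of $\pi_1(B)$ is induced by a homeomorphism, so we may work in the fibre sum model. There $E$ is a product over the complement $B^\circ$ of $n$ disks $\Delta_1,\dots,\Delta_n$, and over each disk it is a copy of $E(1)$ with a fibre neighborhood removed. Represent the $a_i$ and $b_i$ by simple closed curves in $B^\circ$ which are disjoint except for one transverse point of each $a_i\cap b_i$.

The spin structure on $B^\circ\times T^2$ is the product of spin structures on the two factors. The one on $B^\circ$ is nonbounding along $\partial\Delta_1$, because otherwise $E(1)$ would be spin. A spin pair of pants has an even number of nonbounding boundary circles. So an isotopy in $B$ that pushes $b_i$ across $\Delta_1$ changes the spin structure along $b_i$. The complement of the curves $b_1,\dots,b_h$ is connected, so we can do this to any one of them without moving the others, carrying the $a_i$ along. Free homotopy classes in $E$ do not change. We may therefore assume that the spin structure is bounding along every $b_i$.

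Cut $E$ along the 3-tori $b_i\times T^2$ and fill in the boundary components with copies of $D^2\times T^2$. This produces $E(n)$. The associated cobordism from $E(n)$ to $E$ is formed by attaching $h$ copies of $D^2\times T^2\times[-1,1]$. By our choice of the $b_i$, the spin structure of $E$ extends over it. In particular $E(n)$ is spin and $n$ is even.

Each copy contributes one 1-handle, two 2-handles and one 3-handle. Consider the level just below the 3-handles. Seen from above, it is the result of spin surgery on the $b_i$ in $E$. Seen from below, it is the result of spin surgery on $2h$ circles in $E(n)\#h(S^1\times S^3)$. Each of these circles is a product of conjugates of loops in fibres of $E(n)$, and so is null-homotopic. The level is therefore
$$E(n)\,\#\,h(S^1\times S^3)\,\#\,2hS.$$
The circle $a_i$ runs once over the $i$th 1-handle and over no other. It is thus freely homotopic to the circle factor of the $i$th copy of $S^1\times S^3$, and surgery on it with either framing removes that summand.
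\endproof

\begin{proposition}\label{P:double}
Let $H$ be an ample globally generated line bundle on $Y$. Suppose that $e\ge3$ and that $Y(2,eH)$ is spin. Then $n=(e-1)H^2$ is even and
$$Y(2,eH)\#S\cong Y(2,(e-2)H)\,\#\,E(n)\,\#\,2gS,$$
where $g=1+(K_Y+(e-1)H)\cdot H$.
\end{proposition}

\proof
Let $B=\{b=0\}\in|H|$ be a smooth curve, of genus $h$. Blow up $Y\times\C$ along $B\times\{0\}$, and let $P\to B$ be the exceptional ruled surface. The line bundle $2(eH-2P)$ is generated by the sections $\sum_{j=0}^4f_jb^jt^{4-j}$ with $f_j\in H^0(Y,(2e-j)H)$. A general such section vanishes on a smooth divisor transverse to $Y$, $P$ and $Y\cap P$. Let $\cV$ be the double cover branched along this divisor.

The nearby fibre of $\cV$ is $Y(2,eH)$. The central fibre is the union of $M_1=Y(2,(e-2)H)$ and a double cover $E$ of $P$. They meet along the preimage $C$ of $B$ in $M_1$, which has genus $g$ by adjunction. On $\cV$ we have
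\begin{equation}\label{E:canonical}
K_\cV+E=(K_Y+P)+(eH-2P)+P=K_Y+eH.
\end{equation}
This class is even by Lemma \ref{L:basic}, so the trace of $M_1\#_CE$ is spin by Lemma \ref{L:w2}.

The branch curve in $P$ is smooth and has degree $4$ on the fibres, so it contains no fibre. Hence $E\to B$ is an elliptic fibration with reduced fibres. By \eqref{E:canonical}, $K_E$ is the pull-back of a line bundle on $B$ of degree $(K_Y+eH)\cdot H$. So $E$ is relatively minimal, and the canonical bundle formula gives
$$\chi(\cO_E)=(K_Y+eH)\cdot H-(2h-2)=(e-1)H^2=n.$$

The projection $E\to B$ restricts to a double cover $C\to B$ with $2(e-2)H^2>0$ branch points. Choose an embedded bouquet of standard generators of $\pi_1(B)$ that misses these points. By pushing some of its loops across a branch point, we can arrange that the bouquet lifts to $C$. The lift has connected complement, so it extends to a cell structure on $C$ with one vertex and one face. Its $2h$ loops generate $\pi_1(E)$. Lemma \ref{L:mandelbaum} now gives
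$$Y(2,eH)\#S\cong M_1\#E'\#(2g-2h)S,$$
and $E'\cong E(n)\#2hS$ with $n$ even by Lemma \ref{L:elliptic}.
\endproof

%
%
\section{Dissolving}\label{S:dissolving}

Let $X$ be an iterated cyclic cover of the plane, and let $H$ denote the pull-back of the class of a line. Then
$$K_X=\kappa H,\qquad \kappa=\sum(d_i-1)m_i-3.$$
By Lemma \ref{L:basic}, $X$ is simply connected, and it is spin exactly when $\kappa$ is even. For any $i$ we can write $X=Y(d_i,m_iH)$, where $Y$ is defined by the other equations. All summands in \eqref{E:one} and \eqref{E:two} with $L=m_iH$ are then diffeomorphic to iterated cyclic covers, since their branch curves can be chosen to come from the plane.

\begin{proof}[Proof of Theorem \ref{T:main}]
We show that $s(X)=1$, by induction first on the degree $\prod d_i$ and then on $\sum m_i$. Equations with $d_i=1$ can be discarded. If $\kappa=-2$, then $X$ is the quadric $S$. If $\kappa=0$, then $X$ is a K3 surface. So assume $\kappa\ge2$, that is, $\sum(d_i-1)m_i\ge5$. One of the following then holds:
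\begin{itemize}
\item[(a)] some $d_i\ge3$;
\item[(b)] $d_i=d_j=2$ and $m_i=m_j$ for some $i\ne j$;
\item[(c)] $d_i=2$ and $m_i\ge3$ for some $i$.
\end{itemize}
Indeed, if (a) and (c) fail, there are at least three equations and every $m_i$ is $1$ or $2$.

In cases (a) and (b) put $m=m_i$, and apply \eqref{E:one} or \eqref{E:two} with $L=mH$. This gives $X\cong M_1\#_CM_2$ with spin trace, where $M_1$ and $M_2$ are spin iterated cyclic covers of smaller degree. We have $K_{M_1}=(\kappa-2m)H$ and $C\in|mH|$ on $M_1$, so
$$2g(C)-2=(\kappa-m)\,H\cdot C.$$
If $m\le2$, then $\kappa\ge m$ by assumption. If $m\ge3$, then $\kappa\ge2m-3\ge m$. Hence $g(C)\ge1$, and Lemmas \ref{L:mandelbaum} and \ref{L:count} give $s(X)=1$.

In case (c) apply Proposition \ref{P:double} with $e=m_i$. The first summand is a spin iterated cyclic cover of the same degree with smaller $\sum m_i$, and $s(E(n))=1$. Also $g=1+(\kappa-1)H^2\ge1$, with $H^2$ computed on $Y$. Again Lemma \ref{L:count} gives $s(X)=1$.
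\end{proof}

For Theorem \ref{T:opposite} we find the first copy of $S$ inside the connected sum itself, as Gompf \cite{gompf} did for elliptic surfaces.

\begin{lemma}\label{L:spheres}
Let $V$ be a complete intersection surface. If $V\ne\CP^2$, the complement of a smooth hyperplane section contains an embedded sphere of square $-2$. If $V$ is neither $\CP^2$ nor the quadric, it contains two such spheres meeting transversely in one point.
\end{lemma}

\proof
Write the multidegree as $d_1\ge\dots\ge d_r\ge2$. The affine equations $x_1x_2=x_3^k$ and $x_4=\dots=x_{r+2}=0$ define an $A_{k-1}$ singularity. Their degrees are at most $d_1,\dots,d_r$ provided $k\le d_1$. If $r\ge2$, the equations $x_1x_2=x_3x_4$, $x_4=x_3^2$ and $x_5=\dots=x_{r+2}=0$ have degree at most $2$ and define an $A_2$ singularity.

Perturb such a system slightly to general polynomials of degrees $d_1,\dots,d_r$. The result is a smooth complete intersection, transverse to the hyperplane at infinity, whose affine part contains the Milnor fibre of the singularity. The Milnor fibres of $A_1$ and $A_2$ contain the required spheres. Finally, all pairs consisting of a smooth complete intersection of the given multidegree and a smooth hyperplane section are diffeomorphic.
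\endproof

\begin{proof}[Proof of Theorem \ref{T:opposite}]
By Theorems \ref{T:acd} and \ref{T:main}, every iterated cyclic cover has $s=1$, with either orientation. So it is enough to write $V\#\overline{V'}$ as a connected sum of such manifolds and at least one copy of $S$.

A complete intersection other than $\CP^2$ with $\kappa<0$ is either $S$ or $\CP^2\#k\CPbar\cong S\#(k-1)\CPbar$ with $k=5$ or $6$. If $V$ or $V'$ is of this kind, we are done. If both have $\kappa=0$, they are K3 surfaces and Theorem \ref{T:elliptic} applies. After reversing orientation if necessary, we may thus assume that $\kappa(V)\ge1$ and $\kappa(V')\ge0$.

Apply Proposition \ref{P:cuts} in projective space, using case (1) if some $d_i\ge3$ and case (2) otherwise. This gives $V\cong M_1\#_CM_2$, where $M_2$ is diffeomorphic to an iterated cyclic cover, $M_1$ is a complete intersection with $\kappa(M_1)=\kappa(V)-2\ge-1$, and $C$ is a hyperplane section of $M_1$. In particular $M_1\ne\CP^2$ and $g=g(C)\ge1$. If $V$ is spin, so is the trace. If $V$ is not spin, neither is $M_1$.

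By Lemma \ref{L:spheres} there is a sphere $\Sigma$ of square $-2$ in $M_1\setminus C$, and there are spheres $\Sigma_1,\Sigma_2$ of square $+2$ in $\overline{V'}$ that meet once. Tube $\Sigma$ to $\Sigma_1$ in $(M_1\setminus C)\#\overline{V'}$. We obtain a sphere of square $0$ that meets $\Sigma_2$ once. Since $\Sigma_2$ has even square, a neighborhood of their union is a punctured copy of $S$. Hence $M_1\#\overline{V'}\cong U\#S$ with $C\subset U$, and
$$V\#\overline{V'}\cong(U\#_CM_2)\#S.$$

Both $U$ and $U\#_CM_2$ are simply connected. If $V$ and $V'$ are spin, then $U$ is spin and induces the same spin structure near $C$ as $M_1$ does, so the trace of $U\#_CM_2$ is spin. Otherwise neither $U$ nor $U\#_CM_2$ is spin. In both cases Lemma \ref{L:mandelbaum} gives
$$V\#\overline{V'}\cong U\#M_2\#2gS\cong M_1\#M_2\#\overline{V'}\#(2g-1)S,$$
which has the required form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:ample}]
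We first note that $s(X)<\infty$ for every simply connected spin projective surface $X$. Such a surface is minimal, so it is either a Hirzebruch surface or has nef canonical class. In either case $0\le c_1^2\le3c_2$. If $\sigma(X)=-16k<0$, the first inequality gives $b_2^+\ge4k-1\ge3k$. If $\sigma(X)=16k>0$, the second gives $b_2^-\ge16k-1\ge3k$. So $X$ has the intersection form of a standard manifold, and Wall's theorem applies.

Take $A=H$ in Proposition \ref{P:cuts}, and write $|d|=\sum d_i$ and $Y=V(1,\dots,1)$. By the Lefschetz theorem each $V(d)$ is simply connected, and it is spin exactly when $K_Z+|d|H$ is even. In that case the traces in Proposition \ref{P:cuts} are spin.

For a spin $V(d)$ with $|d|\ge r+2$, we use case (2) of that proposition if at least two entries of $d$ exceed $1$, and case (1) otherwise. In case (2), each summand has smaller $|d|$, or the same $|d|$ and fewer entries exceeding $1$. In case (1), one summand has smaller $|d|$ and the other is a spin surface $Y(2,eH)$. In both cases
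$$2g(C)-2=(K_Z+(|d|-1)H)\cdot C,$$
and $C$ is a positive integer multiple of $H^{r+1}$ in homology. Hence $g(C)\to\infty$ as $|d|\to\infty$.

The number $g$ in Proposition \ref{P:double} is at least $1$ for all large $e$. By Lemma \ref{L:count} and induction on $e$, the numbers $s(Y(2,eH))$ of the spin double covers are bounded by the maximum of finitely many of them. The same argument, with Lemma \ref{L:mandelbaum} and the decompositions just described, now gives an $\ell$ such that $s\le\ell$ for all spin $Y(2,eH)$ and all spin $V(d)$. For all but finitely many $d$ we have $2g(C)\ge\ell$, and one more application of Lemma \ref{L:count} gives $s(V(d))=1$.
\end{proof}

\noindent{\bf Remarks on the proof.} The difference from the work of Mandelbaum and Moishezon lies in the choice of degeneration. Letting a hypersurface of degree $d$ break into a hyperplane and a hypersurface of degree $d-1$ corresponds to $\sum\mu_i=1$ in the proof of Proposition \ref{P:cuts}. The second component is then a blown-up surface, so the trace is not spin. This does no harm once a copy of $\CP^2$ has been added, but it rules out that degeneration for our purpose. Taking $\sum\mu_i=2$ preserves the spin structure, at the cost of leaving the class of complete intersections. This is why the induction runs over iterated cyclic covers, and why Lemma \ref{L:elliptic} is needed.

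\end{document}
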